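# The removal of the multiple points of a finite map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\colon X\to Y$ be a finite map of affine schemes of finite type over an infinite field, and let $t$ be the dimension of its Hilbert scheme of triple points. Suppose $2q\ge t+3$. We prove that $f$ lifts to a closed embedding in $Y\times\mathbf A^q$ if and only if the ideal of the diagonal of $X\times_YX$ is generated by $q$ alternating tensors. This range is sharp. If $2q\ge t+6$ and the characteristic is not 2, then the embeddings modulo elementary automorphisms correspond bijectively to the generating tuples modulo elementary matrices. These results are algebraic counterparts of Haefliger's embedding theorems, and they require no hypothesis of flatness, smoothness, or corank.

For curvilinear $f$, a similar criterion governs the removal of the $r$-fold points, and yields a converse to the $r$-fold-point formula. Finally, over an algebraically closed field of characteristic 0, every smooth affine $n$-fold with a dense orbit under a semisimple group embeds in $\mathbf A^{\lfloor 3n/2\rfloor+3}$. This bound is within 2 of the best possible.

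## 1. Introduction

**(1.1) Overview.** Multiple-point theory attaches to a finite map $f\colon X\to Y$ the loci $M_r$ and $N_r$ of source and target $r$-fold points, and the Hilbert scheme $\operatorname{Hilb}^r_f$ of length-$r$ subschemes of the fibers. Kleiman [12], [13] found formulas for the associated cycle classes. Kleiman, Lipman, and Ulrich [14] showed that, for suitable curvilinear maps of codimension one, the formulas enumerate well-behaved schemes. Such results prove that multiple points exist. We take up the converse question: when can they be removed?

Say $X=\operatorname{Spec}B$ and $Y=\operatorname{Spec}R$. A tuple $g\in B^q$ defines a lifting
$$(f,g)\colon X\longrightarrow Y\times\mathbf A^q,$$
which is a closed embedding exactly when $g$ generates the $R$-algebra $B$. Locally on $Y$, the only obstruction to finding such a $g$ is the differential corank of $f$; see [14, (2.7)]. Globally, the problem is nonlinear.

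There is, however, a linear necessary condition. Let $I\subset B\otimes_RB$ be the ideal of the diagonal. If $g$ generates $B$, then $I$ is generated by the alternating tensors
$$\delta g_i:=1\otimes g_i-g_i\otimes1.$$
Set $t(f):=\dim\operatorname{Hilb}^3_f$. Our main results, Theorems (3.1) and (4.1), are these.

* If $2q\ge t(f)+3$, and if $I$ is generated by any $q$ alternating tensors, then $B$ is generated by $q$ elements.
* If $2q\ge t(f)+6$ and the characteristic is not 2, then $\delta$ induces a bijection
$$\frac{\{\text{generating $q$-tuples of the algebra }B\}}{\text{elementary automorphisms of }\mathbf A^q_Y}\ \xrightarrow{\ \sim\ }\ \frac{\{\text{alternating generating $q$-tuples of }I\}}{\text{elementary matrices}}.$$

The matrices here have symmetric tensors as entries. Thus, in these ranges, the existence and the classification of embeddings become questions about the generators of one module. Proposition (3.4) shows that the first range cannot be enlarged for any $q\ge2$.

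The model is Haefliger's theorem [10]. It says that, for $2m\ge3n+3$, a closed $n$-manifold embeds in $\mathbf R^m$ if and only if its deleted square maps equivariantly to $S^{m-1}$. Melikhov [17] proved a version for liftings of generic piecewise linear maps and fold maps, in a range that matches ours. In algebra, Shukla and Williams [20] noted that a quadratic étale algebra needs as many generators as its trace-zero line bundle.

Our existence proof replaces the given tensors by differences one at a time. That strategy is Gromov and Eliashberg's [9]; see also Szűcs [22]. The algebraic tool that makes it work is Proposition (2.3). Suppose a family of subschemes of the fibers has its total space embedded in $X$. Then we may prescribe a function on that family, modulo constants, and still keep enough freedom to put all the other multiple points in general position.

**(1.2) Applications.** A smooth affine $n$-fold embeds in $\mathbf A^{2n+1}$; see Kaliman [11] and Srinivas [21]. It need not embed in $\mathbf A^{2n}$, by Bloch, Murthy, and Szpiro [3]. For more history, see [6]. Corollary (3.2) gives a necessary and sufficient condition for it to embed in $\mathbf A^m$ whenever $2m\ge3n+3$.

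First and Reichstein [7] proved that a finite étale algebra over a $d$-dimensional ring containing an infinite field has $d+1$ generators. This bound is sharp [20]. Corollary (3.3) lowers it to $\lfloor d/2\rfloor+2$ for Galois algebras of odd degree, where the new bound is again sharp. It does the same for all finite étale algebras in characteristic 2.

Suppose $f$ is curvilinear, as in [14]. Theorem (3.5) determines when some lifting has no $r$-fold points, provided $\dim N_{r+1}<r(q-1)$. It parallels a topological theorem of Mabillard and Wagner [16]. In the critical dimension, Corollary (3.6) says that the class of the $r$-fold points on the Hilbert scheme is the only obstruction.

Eliashberg and Gromov [5] and Schürmann [19] proved that a Stein manifold of dimension $n\ge2$ embeds holomorphically in $\mathbf C^{\lfloor3n/2\rfloor+1}$. By [3], there is no such theorem for all affine varieties. In Section 5, we remove double points by sweeping them to infinity with a group action. We obtain the algebraic bound $\lfloor3n/2\rfloor+3$ for every smooth affine variety with a dense orbit under a semisimple group. For example, the group $E_8$ embeds in $\mathbf A^{375}$, whereas the general bound is 497.

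**(1.3) Hypotheses.** Throughout, $k$ is an infinite field and all schemes are of finite type over $k$. A point means a point with values in an algebraic closure $K$ of $k$. The empty set has dimension $-\infty$. Until Section 5, $f\colon X\to Y$ is a finite map of affine schemes, with rings $R\to B$. We call $f$ *curvilinear* if its geometric fibers embed in the affine line.

The hypothesis on $t(f)$ is the only condition of general position in the main theorems. If $f$ is curvilinear, then $t(f)=\dim N_3$. If $f$ is a general linear projection of a smooth affine $n$-fold onto $\mathbf A^n$, then $t(f)\le n$, although $f$ may have large corank.

Two questions remain open. First, we do not know the sharp range in Theorem (4.1). Second, the criterion of Corollary (3.2) involves the choice of a Noether normalization. We do not know how to replace it by a condition on $X\times X$ alone, because finiteness is essential in Lemma (2.5).

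## 2. Clean subschemes

**Lemma (2.1)** *Let $P$ be a constructible subset of a scheme, $V$ a dense open subset of an affine space, and $\Sigma\subset P\times V$ a constructible set. Suppose the fiber of $\Sigma$ over each point of $P$ is empty or has codimension at least $c$. Then the fiber over a general $v\in V(k)$ has dimension at most $\dim P-c$. In particular, it is empty if $\dim P<c$.*

**Proof.** We have $\dim\Sigma\le\dim P+\dim V-c$, and $V(k)$ is dense. ∎

In this situation, we say that each point of $P$ *imposes $c$ conditions*. We use the lemma freely.

**Definition (2.2)** Let $\operatorname{Univ}^r_f\to\operatorname{Hilb}^r_f$ be the universal family, and $\mathcal B_r$ the direct image of its structure sheaf. Set
$$\mathcal E_r:=\mathcal B_r/\mathcal O.$$
This sheaf is locally free of rank $r-1$. Each $b\in B$ gives a section $\bar b$ of $\mathcal E_r$, whose zero scheme is $\operatorname{Hilb}^r_{(f,b)}$.

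Let $C$ be a closed subscheme of $\operatorname{Hilb}^r_f$. Its *members* are the subschemes of $X_K$ corresponding to its points. Let $\widetilde C$ be its preimage in $\operatorname{Univ}^r_f$. Call $C$ *clean* if $\widetilde C\to X$ is a closed embedding.

**Proposition (2.3)** *Let $C$ be clean, and set $B_C:=\{b\in B:\bar b|_C=0\}$. Let $\zeta$ be a subscheme, of length at least 2, of a geometric fiber of $f$.*

*(1) Every section of $\mathcal E_r|_C$ has the form $\bar b|_C$.*

*(2) If $\zeta$ lies in no member of $C$, then some element of $B_C$ is nonconstant on $\zeta$.*

*(3) If no length-2 subscheme of $\zeta$ lies in a member of $C$, then $B_C\otimes_kK\to\mathcal O_\zeta$ is surjective.*

**Proof.** The scheme $\widetilde C$ is affine, and $\widetilde C\to C$ is finite and surjective. So $C$ is affine by Chevalley's theorem. Hence
$$H^0(\mathcal E_r|_C)=\mathcal O(\widetilde C)/\mathcal O(C).$$
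Since $B\to\mathcal O(\widetilde C)$ is surjective, (1) holds. Moreover, $B_C$ is the preimage of $\mathcal O(C)$. So it is an $R$-subalgebra containing the ideal of $\widetilde C$.

Consider (2). If $\zeta\not\subset\widetilde C_K$, then that ideal spans a nonzero ideal of $\mathcal O_\zeta$, which cannot consist of constants. Suppose $\zeta\subset\widetilde C_K$. If all of $\mathcal O(C)$ were constant on $\zeta$, then $\zeta$ would lie in a fiber of $\widetilde C\to C$, that is, in a member. Thus (2) holds.

In (3), the image is a subalgebra $A'$ of $\mathcal O_\zeta$. By (2), no fiber of $\zeta\to\operatorname{Spec}A'$ contains a subscheme of length 2. So this map is a closed embedding. ∎

Let $V_C$ be the $k$-span of a finite set of generators of the $R$-module $B_C$. Since $R$ is constant on $\zeta$, Assertions (2) and (3) remain true with $V_C$ in place of $B_C$.

**Definition (2.4)** Set $T:=B\otimes_RB$, viewed as a $B$-algebra through the first factor, and let $I$ be the ideal of the diagonal. Let $\Lambda\subset I$ be the $R$-module spanned by the tensors $a\otimes b-b\otimes a$. Its elements are called *alternating*. A *row* is a tuple of alternating tensors that generates $I$.

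Let $S$ be the $R$-subalgebra of $T$ generated by the tensors $b\otimes1+1\otimes b$. Then $\Lambda$ is an $S$-module. Call two rows of length $q$ *equivalent* if they lie in the same orbit under the group $E_q(S)$ generated by the elementary matrices. Finally, fix generators $b_i$ of the $R$-module $B$. Let $V\subset S$ be the $k$-span of $1$ and the tensors $b_i\otimes1+1\otimes b_i$.

Here are three basic facts.

First, replacing $f$ by $(f,z)$ replaces $T$ by $T/(\delta z)$, and replaces $I$, $\Lambda$, and $S$ by their images. Also, $I=0$ if and only if $f$ is a closed embedding. Hence $g$ generates $B$ if and only if $\delta g$ is a row.

Second, suppose $\operatorname{char}k\ne2$. Then $T=S\oplus\Lambda$ is the decomposition into symmetric and antisymmetric tensors. Taking antisymmetric parts yields
$$\Lambda\cap T\Psi=S\Psi\quad\text{for every subset }\Psi\subset\Lambda.\tag{2.4.1}$$

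Third, $\operatorname{Univ}^2_f=\mathbf P(I)$; compare [13]. Indeed, let $D$ be a $B$-algebra. A $D$-valued point of $\operatorname{Univ}^2_f$ over $X$ is a locally free quotient algebra of rank 2 of
$$D\otimes_BT=D\oplus(D\otimes_BI)$$
through which the projection onto $D$ factors. It amounts to a quotient of the $D\otimes_BT$-module $D\otimes_BI$ that is invertible over $D$.

Under this identification, $\mathcal E_2=\bigwedge^2\mathcal B_2$ pulls back to $\mathcal O(1)$, and the section $a\wedge b$ pulls back to $a\otimes b-b\otimes a$. So each element of $\Lambda$ defines a section of $\mathcal E_2$, and $\delta b$ defines $\bar b$. For $\Psi\subset\Lambda$, let $C(\Psi)\subset\operatorname{Hilb}^2_f$ be the zero scheme. Its preimage in $\operatorname{Univ}^2_f$ is $\mathbf P(I/T\Psi)$.

Call a point $\zeta$ of $\operatorname{Hilb}^3_f$ a *triple*, and a point $(x,\zeta)$ of $\operatorname{Univ}^3_f$ a *pointed triple*. The pointed triples form a scheme of dimension $t(f)$. Each one gives a homomorphism
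$$T\to\mathcal O_\zeta,\qquad a\otimes b\mapsto a(x)\,b|_\zeta .$$
It maps $V\otimes K$ onto $\mathcal O_\zeta$. The image of $I$ generates the ideal $\mathfrak m$ of $x$ in $\mathcal O_\zeta$, and $\dim_K\mathfrak m=2$. Say that $(x,\zeta)$ *kills* $\Psi$ if this homomorphism does.

**Lemma (2.5)** *Suppose no pointed triple kills $\Psi$. Then $C(\Psi)$ is clean. Moreover, an alternating tensor vanishes on $C(\Psi)$ if and only if it lies in $T\Psi$.*

**Proof.** Set $Q:=I/T\Psi$. It is a finite $B$-module because $f$ is finite. Its fiber at a point $x$ is $\mathfrak n/(\Psi)$, where $\mathfrak n$ is the ideal of $x$ in the ring of the fiber of $f$ through $x$.

Suppose this quotient has dimension at least 2. Then a composition series yields an ideal that contains $\Psi$ and has codimension 2 in $\mathfrak n$. This ideal defines a pointed triple killing $\Psi$, contrary to hypothesis.

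Hence $Q$ is locally cyclic over $B$. So $T$ acts on $Q$ through the ring
$$D:=\operatorname{End}_B(Q)=B/\operatorname{Ann}_B(Q),$$
and $Q$ is an invertible $D$-module. Therefore $\mathbf P(Q)=\operatorname{Spec}D$ and $H^0(\mathcal O(1))=Q$. Both assertions follow. ∎

**Proposition (2.6)** *Suppose no pointed triple kills $\Psi$. Let $\phi\in\Lambda$, and let $Z$ be the set of triples containing a member of $C(\Psi\cup\{\phi\})$. Then there is a $z\in B$ such that*
$$\delta z\equiv\phi \pmod{T\Psi}\qquad\text{and}\qquad t(f,z)\le\max\{t(f)-2,\ \dim Z-1\}.$$

**Proof.** Set $C:=C(\Psi)$. By (2.5) and (2.3)(1), some $z_0$ satisfies the congruence, and so does every $z\in z_0+V_C$. Consider the requirement that $z$ be constant on a triple $\zeta$.

If $\zeta$ contains no member of $C$, then it imposes two conditions by (2.3)(3). If $\zeta$ contains a member of $C$ at which $\phi\ne0$, then no $z$ meets the requirement. The remaining triples lie in $Z$, and each imposes one condition by (2.3)(2). So a general $z$ works. ∎

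## 3. The existence of liftings

**Theorem (3.1)** *Assume $2q\ge t(f)+3$. Then $f$ lifts to a closed embedding in $Y\times\mathbf A^q$ if and only if there is a row of length $q$. Moreover, if $\operatorname{char}k\ne2$, then every row of length $q$ is equivalent to one of the form $\delta g$.*

**Proof.** Necessity was noted after (2.4). For the rest, induct on $q$. If $q=0$, then $I=0$, and $f$ is a closed embedding.

Let $\psi$ be a row of length $q\ge1$. For general $s_2,\dots,s_q\in V$, set
$$\psi_j':=\psi_j+s_j\psi_1\qquad\text{and}\qquad\Psi:=\{\psi_2',\dots,\psi_q'\}.$$
Suppose a pointed triple kills $\Psi$ for some choice of the $s_j$. Then $\psi_1$ alone generates $\mathfrak m$. So $s\mapsto s\psi_1$ maps $V\otimes K$ onto $\mathfrak m$. Hence each pointed triple imposes $2(q-1)$ conditions. Since $2(q-1)>t(f)$, none kills the general $\Psi$.

Apply (2.6) with $\phi:=\psi_1$. The set $Z$ is empty because $\psi$ is a row. We obtain a $z$ such that $(\delta z,\psi'_2,\dots,\psi'_q)$ is a row and
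$$t(f,z)\le t(f)-2\le2(q-1)-3 .$$
So $(\psi_2',\dots,\psi_q')$ is a row for the map $(f,z)$. By induction, $(f,z)$ lifts to a closed embedding $(f,z,g_2,\dots,g_q)$.

Suppose $\operatorname{char}k\neq2$. By (2.4.1), $\psi$ is equivalent to $(\delta z,\psi_2',\dots,\psi'_q)$. By induction, we may take $(\delta g_2,\dots,\delta g_q)$ equivalent to $(\psi'_2,\dots,\psi'_q)$ modulo $\delta z$. Elementary matrices lift to $S$, and the resulting discrepancies lie in $S\,\delta z$ by (2.4.1). Hence $\psi$ is equivalent to $(\delta z,\delta g_2,\dots,\delta g_q)$. ∎

**Corollary (3.2)** *Let $X$ be a smooth affine variety of dimension $n$, and assume $2m\ge3n+3$. Then the following conditions are equivalent:*

*(i) There is a closed embedding $X\to\mathbf A^m$.*

*(ii) There is a finite map $f\colon X\to\mathbf A^n$, with $t(f)\le n$, whose diagonal ideal is generated by $m-n$ alternating tensors.*

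**Proof.** By (3.1), (ii) implies (i). Conversely, let $f$ be a general linear projection of $X\subset\mathbf A^m$. It is finite, and the remaining $m-n$ coordinates give a row. We must bound $t(f)$.

The length-3 subschemes of $X$ form a scheme of dimension $3n$. One that is not collinear imposes $2n$ conditions on $f$ if it is to lie in a fiber. One on a line contained in $X$ lies in no fiber, as $f$ is finite.

The others lie on lines not contained in $X$. Each such line is spanned by a length-2 subscheme of $X$, and contains only finitely many length-3 subschemes of $X$. So these subschemes form a family of dimension at most $2n$, and each imposes $n$ conditions. Thus $t(f)\le n$. ∎

**Corollary (3.3)** *Let $B$ be finite and étale over $R$, and set $d:=\dim R$. Assume either that $B$ is Galois with a group of odd order or that $\operatorname{char}k=2$. Then $B$ is generated by $\lfloor d/2\rfloor+2$ elements.*

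**Proof.** Here $t(f)\le d$. So, by (3.1), it suffices to find one alternating tensor generating $I$, and to pad it with zeros. The ideal $I$ is the ring of the complement of the diagonal. On this complement, the involution $\iota$ exchanging the factors acts freely.

In the Galois case, $X\times_YX$ is the disjoint union of the graphs of the elements $\sigma$ of the group. The involution exchanges the graphs of $\sigma$ and $\sigma^{-1}$, which are distinct for $\sigma\ne1$. Pick one graph from each such pair, and let $e$ be the idempotent of their union. Then $e-\iota e$ generates $I$.

In characteristic 2, use the fact that the trace of a free action is surjective. It shows that the idempotent generating $I$ has the form $u+\iota u=u-\iota u$. ∎

In positive characteristic, an affine scheme that is étale over $\mathbf A^n$ admits a finite étale map to $\mathbf A^n$, by Achinger [1, Prop. 5.2.1]. So, in characteristic 2, every such scheme embeds in $\mathbf A^{\lfloor3n/2\rfloor+2}$.

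**Proposition (3.4)** *Let $k=\mathbf R$ and $q\ge2$. Then there is a Galois algebra $B/R$ of degree 3, with $\dim R=t(f)=2q-2$, that is not generated by $q$ elements. Hence the range in (3.1) is sharp, and so is the bound for odd degree in (3.3) for every $d\ge2$.*

**Proof.** Write $z_j=x_j+iy_j$, and define $X\subset\mathbf A^{2q}_{\mathbf R}$ by
$$\textstyle\sum_j|z_j|^2=1\qquad\text{and}\qquad\operatorname{Im}(z_q^3)=0 .$$
The group $G:=\mathbf Z/3$ acts freely on $X$ through multiplication by a primitive cube root of unity $\omega$. Set $Y:=X/G$.

The space $E:=X(\mathbf R)$ is the join of $S^{2q-3}$ with six points. So it is a finite free $G$-complex of dimension $2q-2$, and it is $(2q-3)$-connected.

Let $F$ be the space of ordered triples of distinct points of $\mathbf R^q$, with $G$ acting cyclically. Suppose $g\in B^q$ generates $B$. Then $x\mapsto(g(x),g(\omega x),g(\omega^2x))$ is an equivariant map $E\to F$.

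Modulo translations and dilations, $F/G$ is a connected noncompact manifold of dimension $2q-1$. So it has the homotopy type of a complex of dimension at most $2q-2$. By obstruction theory, there is therefore an equivariant map $F\to E$.

Let $\rho\colon E\to E$ be the composition. The ring $H^*(F,\mathbf Q)$ is generated in degree $q-1$ by [4], and $H^{q-1}(E,\mathbf Q)=0$. Hence $\rho^*$ vanishes in positive degrees, and $\rho$ has Lefschetz number 1. However, the Lefschetz number of an equivariant self-map of a finite free $G$-complex is divisible by 3, as one sees on cellular chains. This contradiction proves the first assertion.

There is a row of length $q$ by the proof of (3.3), so (3.1) fails when $2q=t(f)+2$. For odd $d$, multiply $X$ and $Y$ by $\mathbf A^1$. ∎

**Theorem (3.5)** *Let $r\ge2$ and $q\ge1$. Assume that $f$ is curvilinear and that $\dim N_{r+1}<r(q-1)$. Then $f$ has a lifting $X\to Y\times\mathbf A^q$ all of whose fibers have length less than $r$ if and only if $\mathcal E_r^{\oplus q}$ has a nowhere vanishing section on $\operatorname{Hilb}^r_f$.*

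**Proof.** Such a lifting $(f,g)$ gives the section $(\bar g_1,\dots,\bar g_q)$. Conversely, let $(\psi_1,\dots,\psi_q)$ be a nowhere vanishing section. Induct on $q$.

Since $f$ is curvilinear, each $\operatorname{Hilb}^j_f$ is finite over $Y$, and so affine; its image is $N_j$. Let $h\colon\operatorname{Hilb}^r_f\to Y$ be the structure map. Take general $s_2,\dots,s_q$ in a finite-dimensional space generating the $R$-module $\operatorname{End}(\mathcal E_r)$. Let $C$ be the zero scheme of the sections $\psi'_j:=\psi_j+s_j\psi_1$ for $j\ge2$.

A finite subscheme $\xi$ of a fiber of $h$ can lie in $C$ only if $\psi_1$ vanishes nowhere on $\xi$. Hence $\xi$ imposes $(r-1)(q-1)\operatorname{length}(\xi)$ conditions. In particular,
$$\dim\bigl(h(C)\cap N_{r+1}\bigr)\le\dim N_{r+1}-(r-1)(q-1)\le q-2.\tag{3.5.1}$$

Let us show that $C$ is clean. Let $P$ be the scheme of length-2 subschemes of the fibers of $\operatorname{Univ}^r_f\to X$. Off $N_{r+1}$, those fibers have length at most 1; so $P$ lies over $N_{r+1}$.

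Given a point $x$, embed the fiber of $f$ through $x$ in the affine line. Then the fiber of $\operatorname{Univ}^r_f$ over $x$ becomes a finite subscheme of the space $\mathbf A^{r-1}$ of monic polynomials of degree $r$ vanishing at $x$. Therefore
$$\dim P\le\dim N_{r+1}+r-2 .$$
If $q=1$, then $P$ is empty. If $q\ge2$, then
$$\dim P<r(q-1)+r-2\le2(r-1)(q-1).$$
Each member of $P$ embeds in a fiber of $h$, so imposes $2(r-1)(q-1)$ conditions. Hence none lies in $\widetilde C$. Thus the finite map $\widetilde C\to X$ is a closed embedding.

By (2.3)(1), there is a $z_0$ with $\bar z_0=\psi_1$ on $C$. Take a general $z\in z_0+V_C$. Then $\bar z,\psi_2',\dots,\psi_q'$ have no common zero. So we are done if $q=1$.

Suppose $q\geq 2$, and consider the requirement that $z$ be constant on a member of $\operatorname{Hilb}^{r+1}_f$. A member not lying over $h(C)$ imposes $r$ conditions by (2.3)(3). Any other member imposes one by (2.3)(2). So (3.5.1) yields
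$$\dim N_{r+1}(f,z)\le\max\{\dim N_{r+1}-r,\ q-3\}<r(q-2).$$
The sections $\psi'_2,\dots,\psi'_q$ have no common zero on $\operatorname{Hilb}^r_{(f,z)}$. Hence the induction hypothesis applies to $(f,z)$. ∎

**Corollary (3.6)** *Under the conditions of (3.5), assume that $k$ is algebraically closed and that $\operatorname{Hilb}^r_f$ is smooth of pure dimension $d$. Assume either that $d=(r-1)q$, or that $d=(r-1)q+1$ and $\operatorname{char}k=0$. Then $f$ has a lifting to $Y\times\mathbf A^q$ without $r$-fold points if and only if*
$$c_{r-1}(\mathcal E_r)^q=0\quad\text{in the Chow ring of }\operatorname{Hilb}^r_f .$$

**Proof.** Consider a smooth affine $d$-fold over an algebraically closed field. Murthy [18] proved that a bundle of rank $d$ on it has a nowhere vanishing section if and only if its top Chern class vanishes. Asok, Bachmann, and Hopkins [2, Thm. 2] proved the same for rank $d-1$ in characteristic 0. Apply these theorems to $\mathcal E_r^{\oplus q}$, and use (3.5). ∎

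This Chern class is the $r$-fold-point class of the liftings. Indeed, it is the class of $\operatorname{Hilb}^r_{(f,g)}$ whenever that scheme has the expected dimension.

## 4. The classification of liftings

In this section, $\operatorname{char}k\ne2$. Call two generating $q$-tuples of $B$ *equivalent* if they are related by a sequence of elementary automorphisms,
$$g_i\mapsto g_i+p(g_1,\dots,\widehat{g_i},\dots,g_q),$$
where $p$ is a polynomial over $R$. Equivalent tuples give equivalent rows by (2.4.1). Note that the substitution $(a,b)\mapsto(b,-a)$ is a product of elementary ones.

**Theorem (4.1)** *Assume $2q\ge t(f)+6$. Then $\delta$ induces a bijection from the equivalence classes of generating $q$-tuples of $B$ to the equivalence classes of rows of length $q$.*

**Proof.** Surjectivity holds by (3.1). To prove injectivity, induct on $q$.

If $q\le2$, then $\operatorname{Hilb}^3_f$ is empty. Suppose $\delta g'$ is equivalent to $\delta g$. By (4.2)(2) below, $\delta g'=\epsilon\,\delta g$ for some $\epsilon\in E_q(R)$. By (4.2)(1), the entries of $g'-\epsilon g$ come from $R$. So $g'$ is equivalent to $g$.

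Suppose $q\ge3$. We construct a left inverse $\Phi$ to $\delta$.

Call $z\in B$ *good* if $t(f,z)\le2(q-1)-6$. Suppose $z$ is good and $(\delta z,\psi_2,\dots,\psi_q)$ is a row. By (3.1), there is a generating tuple $(z,g_2,\dots,g_q)$ such that $(\delta g_2,\dots,\delta g_q)$ is equivalent to $(\psi_2,\dots,\psi_q)$ modulo $\delta z$. Denote its class by
$$\langle z;\psi_2,\dots,\psi_q\rangle .$$
By induction, this class depends only on $z$ and on the class of $(\psi_2,\dots,\psi_q)$ modulo $\delta z$.

Call $\Psi\subset\Lambda$ *thin* if no pointed triple kills it, and if the triples containing a member of $C(\Psi)$ form a set of dimension at most $q-3$. This property depends only on the ideal $T\Psi$, and passes to larger ideals.

If $\Psi$ is thin, then every $\phi\in\Lambda$ is congruent modulo $T\Psi$ to $\delta z$ for some good $z$. Indeed, (2.6) gives
$$t(f,z)\le\max\{2q-8,\ q-4\}.$$
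This bound equals $2q-8$ if $q\ge4$, and is negative if $q=3$.

*Step 1.* Let $\psi$ be a row whose *tail* $\Psi:=\{\psi_2,\dots,\psi_q\}$ is thin. Choose a good $z$ with $\delta z\equiv\psi_1$ modulo $T\Psi$, and set
$$[\psi]:=\langle z;\psi_2,\dots,\psi_q\rangle.$$
We show that this class is independent of $z$.

By (4.3)(2) below, after an elementary change of the tail, we may assume that $\psi':=(\psi_3,\dots,\psi_q)$ is thin. Choose a good $w$ with $\delta w\equiv\psi_2$ modulo $T\psi'$. Then $(\delta z,\delta w,\psi')$ is a row, and
$$t(f,z,w)\le t(f,z)\le2(q-2)-3 .$$
By (3.1), there is a generating tuple $(z,w,g')$ with $\delta g'$ equivalent to $\psi'$ modulo $(\delta z,\delta w)$.

Now use (2.4.1). Modulo $\delta z$, the row $(\delta w,\delta g')$ is equivalent to $(\psi_2,\psi')$. Modulo $\delta w$, the row $(-\delta z,\delta g')$ is equivalent to $(-\psi_1,\psi')$. Since $(z,w,g')$ is equivalent to $(w,-z,g')$, we get
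$$\langle z;\psi_2,\psi'\rangle=\langle w;-\psi_1,\psi'\rangle .$$
The right side does not involve $z$. Thus $[\psi]$ is well defined. The definition and the last equation also give two rules.

(a) The class $[\psi]$ is unchanged if we apply $E_{q-1}(S)$ to the tail, or add an element of $S\Psi$ to $\psi_1$.

(b) If $\psi'$ is thin, then $[\psi_1,\psi_2,\psi']=[\psi_2,-\psi_1,\psi']$.

*Step 2.* Let $\psi$ be any row. For $s=(s_2,\dots,s_q)\in S^{q-1}$, set
$$\psi^s:=(\psi_1,\ \psi_2+s_2\psi_1,\ \dots,\ \psi_q+s_q\psi_1).$$
Call $s$ *admissible* if $\psi^s$ has a thin tail. By (4.3)(1) below, for any given $s_2$, the tuple $s$ is admissible for general $s_3,\dots,s_q\in V$. We show that $[\psi^s]$ is the same for all admissible $s$.

First, let $s$ and $\tilde s$ be admissible with $s_2=\tilde s_2$. Replacing $\psi_2$ by $\psi_2+s_2\psi_1$, we may assume $s_2=0$. By (4.3)(2), for general $u_j\in V$, the set
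$$\{\psi_j+s_j\psi_1+u_j\psi_2\}_{j\ge3}$$
is thin, and so is the corresponding set for $\tilde s$. Rules (a), (b), and (a) yield in turn
$$\begin{aligned}[\psi^s]&=[\psi_1,\psi_2,(\psi_j+s_j\psi_1+u_j\psi_2)_{j\ge3}]\\&=[\psi_2,-\psi_1,(\psi_j+s_j\psi_1+u_j\psi_2)_{j\ge3}]\\&=[\psi_2,-\psi_1,(\psi_j+u_j\psi_2)_{j\ge3}].\end{aligned}$$
The last expression does not involve $s$. So $[\psi^s]=[\psi^{\tilde s}]$. The same equation holds if $s_3=\tilde s_3$, since by (a) we may replace $(\psi_2,\psi_3)$ by $(\psi_3,-\psi_2)$.

Now let $s$ and $\tilde s$ be any admissible tuples. For general $v\in V^{q-2}$, all four tuples
$$s,\qquad(s_2,v),\qquad(\tilde s_2,v),\qquad\tilde s$$
are admissible. Consecutive ones share the entry of index 2 or that of index 3. Hence $[\psi^s]=[\psi^{\tilde s}]$. Denote this common class by $\Phi(\psi)$.

*Step 3.* We show that $\Phi$ is invariant under $E_q(S)$. By its definition, it is invariant under adding multiples of $\psi_1$ to the other entries. By (a), it is invariant under the action of $E_{q-1}(S)$ on the tail.

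It remains to treat $\phi:=(\psi_1+\sigma\psi_2,\psi_2,\dots,\psi_q)$ with $\sigma\in S$. Choose $s$ admissible for $\psi$ with $s_2=0$. Then $\phi^s$ is obtained from $\psi^s$ by adding multiples of the second entry to the others. So $[\phi^s]=[\psi^s]$ by (a).

*Step 4.* Finally, we show that $\Phi(\delta g)$ is the class of $g$. By Step 3 and (4.3)(3) below, we may assume that $\delta g$ has a thin tail. Then $\Phi(\delta g)$ is the class of $(z,g_2,\dots,g_q)$, where $z$ is good and
$$\delta(z-g_1)\in T\,\delta g_2+\dots+T\,\delta g_q .$$
No pointed triple kills the tail, so the map $(f,g_2,\dots,g_q)$ has no triples. By (4.2)(1), applied to this map, $z-g_1$ is a polynomial over $R$ in $g_2,\dots,g_q$. Hence $(z,g_2,\dots,g_q)$ is equivalent to $g$. ∎

**Lemma (4.2)** *Assume that $\operatorname{Hilb}^3_f$ is empty.*

*(1) If $\delta b=0$, then $b$ lies in the image $\overline R$ of $R$.*

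*(2) Every element of $S$ acts on $\Lambda$ as an element of $R$.*

**Proof.** Both assertions may be checked after localizing $R$. The fibers have length at most 2, so we may assume $B=\overline R+R\beta$. Then $\Lambda=R\,\delta\beta$. Every endomorphism of a cyclic module is a scalar; thus (2) holds.

Set $\mathfrak c:=\operatorname{Ann}_R(B/\overline R)$. Then $\mathfrak cB\subset\overline R$. Moreover,
$$I\cong B\otimes_R(B/\overline R)\cong B/\mathfrak cB,$$
with $\delta\beta$ corresponding to 1. Write $b=a+a'\beta$ with $a,a'\in\overline R$. If $\delta b=0$, then $a'\in\mathfrak cB$. So $a'\beta\in\mathfrak cB\subset\overline R$. Thus (1) holds. ∎

**Lemma (4.3)** *Assume $q\ge3$ and $t(f)\le2q-6$. Let $\psi$ be a row of length $q$, and let $s_3,\dots,s_q\in V$ be general.*

*(1) The set $\{\psi_2\}\cup\{\psi_j+s_j\psi_1\}_{j\ge3}$ is thin.*

*(2) If $\Psi:=\{\psi_2,\dots,\psi_q\}$ is thin, then so is $\{\psi_j+s_j\psi_2\}_{j\ge3}$.*

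*(3) Let $g\in B^q$ generate $B$. For general $a_j,b_j\in k$, the set $\{\delta(g_j+a_jg_1+b_jg_1^2)\}_{j\ge2}$ is thin.*

**Proof.** The length-2 subschemes $\eta$ of a given triple $\zeta$ form a finite set or a projective line. So the *flags* $\eta\subset\zeta$ form a scheme of dimension at most $2q-5$. Note that $2q-5-(q-2)=q-3$, and that $2(q-2)>t(f)$.

(1) A pointed triple can kill the set only if $\psi_1$ generates $\mathfrak m$. So it imposes $2(q-2)$ conditions. The set can vanish at $\eta$ only if $\psi_1(\eta)\ne0$. So each flag imposes $q-2$ conditions. Thus the set is thin.

(2) Let $Z$ be the set of triples containing a member of $C(\Psi)$. Then $\dim Z\le q-3$.

Suppose $\zeta\notin Z$. Then $\Psi$ generates $\mathfrak m$. Otherwise, $\Psi$ would map into a one-dimensional ideal contained in $\mathfrak m$, and that ideal would define a member of $C(\Psi)$. So the two counts in (1) apply to these triples, with $\psi_2$ in place of $\psi_1$.

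Suppose $\zeta\in Z$. A pointed triple $(x,\zeta)$ does not kill $\Psi$. So it can kill the new set only if it does not kill $\psi_2$. Hence it imposes $q-2$ conditions, and $q-2>\dim Z$. Thus the new set is thin.

(3) Suppose all the functions $g_j+a_jg_1+b_jg_1^2$ are constant on a triple $\zeta$. Then $g_1$ generates $\mathcal O_\zeta$, so $1,g_1,g_1^2$ form a basis. Hence each triple imposes $2(q-1)$ conditions. Similarly, each flag imposes $q-1$ conditions. ∎

**Remark (4.4)** Suppose $B/R$ is Galois of degree 3. Then $S=B\times B$, and $\Lambda$ is free of rank 1 over the second factor. So, for $2q\ge\dim R+6$, the classes of generating $q$-tuples of $B$ correspond bijectively to the orbits of $E_q(B)$ on the unimodular rows of length $q$ over $B$.

## 5. Varieties with large orbits

In this section, $k$ is algebraically closed of characteristic 0.

**Theorem (5.1)** *Let $X$ be a smooth affine variety of dimension $n$, and assume $2m\ge3n+3$. Let $G$ be a connected linear algebraic group, without nontrivial characters, acting on $X$. Assume that*

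*(i) every orbit of a Borel subgroup has dimension greater than $2n-m$, and*

*(ii) every orbit of $G$ has dimension at least $2n-m+3$.*

*Then there is a closed embedding $X\to\mathbf A^{m+1}$.*

**Proof.** Embed $X$ equivariantly as a closed subvariety of a $G$-module, and let $\overline X$ be its projective closure. Let $W$ be the space of functions on $X$ given by polynomials of degree at most 3. Let $H$ be the Hilbert scheme of length-2 subschemes of $X$, and $\widetilde H$ the universal family. The map $\widetilde H\to X$ is smooth of relative dimension $n$.

A general $f\in W^m$ is a finite map $X\to\mathbf A^m$. Its double-point scheme $D:=\operatorname{Hilb}^2_f\subset H$ has dimension at most $2n-m$. The map $\widetilde D\to X$ is proper, and its image is $M_2$. We shall find $f$ and a morphism $\gamma\colon\mathbf A^1\to G$ such that the map
$$\sigma\colon\widetilde H\times\mathbf A^1\to X,\qquad((x,\eta),s)\mapsto\gamma(s)x,$$
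restricts to a closed embedding of $\widetilde D\times\mathbf A^1$.

Grant this for a moment. Extend the function $s+1$ from $\widetilde D\times\mathbf A^1$ to a function $\lambda$ on $X$. Consider the closed embedding
$$X\to X\times\mathbf A^1,\qquad x\mapsto\bigl(\gamma(\lambda(x))^{-1}x,\ \lambda(x)\bigr).$$
Its image misses $M_2\times\mathbf A^1$. Indeed, if $x\in\gamma(s)M_2$, then $\lambda(x)=s+1\ne s$. So its composition with $f\times1$ is finite and has no double points. This composition is the required embedding.

*The choice of $\gamma$.* By generic flatness, for $f$ in a dense open subset of $W^m$, the set $M_2$ lies in a closed subscheme $Z_f\subset\overline X$ of dimension at most $2n-m$ with fixed Hilbert polynomial. Embed the corresponding Hilbert scheme equivariantly in the projective space of a $G$-module $L$.

Take $\phi\colon\mathbf A^e\to G$ as in (5.2) below. Choose an integer $N\geq2$ exceeding the degree, in each variable, of the matrix of $\phi(u)$ on $L$. For general $a,b\in k^e$, set
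$$u_i(s):=s^{N^{e+1-i}}+a_is+b_i\qquad\text{and}\qquad\gamma(s):=\phi(u(s)).$$

*Properness.* For nonzero $v\in L$, the leading coefficient of $\gamma(s)v$ is the lexicographically leading coefficient of $\phi(u)v$. So, by (5.2)(2), the flat limit of $\gamma(s)Z_f$ at $s=\infty$ is stable under a Borel subgroup. It has dimension at most $2n-m$, so it misses $X$ by (i).

Hence the set of pairs $(\gamma(s)x,s)$ with $x\in M_2$ is closed in $X\times\mathbf P^1$. Therefore $\sigma$ is proper on $\widetilde D\times\mathbf A^1$.

*General position of $\gamma$.* Consider the pairs $(x_0,\theta)$, where $x_0\in X$ and $\theta\subset\mathbf A^1$ has length 2. They form a scheme of dimension $n+2$. Call such a pair *degenerate* if $s\mapsto\gamma(s)^{-1}x_0$ is constant on $\theta$.

By (5.2)(1), the general curve $u(s)$ lies in the open set $\Omega$ where $\phi$ is smooth. The map $u\mapsto\phi(u)^{-1}x_0$ from $\Omega$ to the orbit $Gx_0$ is smooth. Moreover, $(a,b)\mapsto u|_\theta$ identifies $\mathbf A^{2e}$ with the space of all maps $\theta\to\mathbf A^e$. So degeneracy imposes $\dim Gx_0$ conditions. By (ii), the degenerate pairs form a set of dimension at most $m-n-1$.

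*General position of $f$.* Now fix $\gamma$. The map $\sigma$ is smooth of relative dimension $n+1$. So the length-2 subschemes $\xi$ of its fibers form a scheme of dimension $3n+2$. We must show that none lies in $\widetilde D\times\mathbf A^1$ for general $f$.

If $\xi\to H$ is an embedding, then $\xi$ imposes $2m$ conditions by (5.3) below, and $2m>3n+2$.

Otherwise, $\xi$ maps to a single point $\eta$ of $H$, and imposes $m$ conditions. Say $\sigma(\xi)=x_0$. Then $\xi$ projects isomorphically onto a subscheme $\theta\subset\mathbf A^1$, and $s\mapsto\gamma(s)^{-1}x_0$ maps $\theta$ into $\eta$. The data $(x_0,\theta,\eta)$ determine $\xi$.

If $(x_0,\theta)$ is not degenerate, then it determines $\eta$. So these $\xi$ form a set of dimension at most $n+2$, and $n+2<m$ by (ii). If $(x_0,\theta)$ is degenerate, then it determines one point of $\eta$. So these $\xi$ form a set of dimension at most $(m-n-1)+n<m$.

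Thus, for general $f$, the restriction of $\sigma$ to $\widetilde D\times\mathbf A^1$ is proper with fibers of length at most 1. Hence it is a closed embedding. ∎

**Lemma (5.2)** *Let $G$ be a connected linear algebraic group without nontrivial characters. Then there are homomorphisms $\phi_1,\dots,\phi_e\colon\mathbf G_a\to G$ such that the map $\phi(u):=\phi_e(u_e)\cdots\phi_1(u_1)$ has these properties:*

*(1) It is smooth off a closed subset of $\mathbf A^e$ of codimension at least 2.*

*(2) Let $v$ be a nonzero vector in a finite-dimensional $G$-module. Then the leading coefficient of $\phi(u)v$, for the lexicographic order with $u_1>\dots>u_e$, spans a line stable under a Borel subgroup.*

**Proof.** The group $G$ is generated by its additive subgroups. So some sequence of them has a dominant product map, which is generically smooth. Begin with this sequence, repeated twice. Then $\phi$ is smooth wherever either of the two blocks is. So (1) holds whatever factors follow.

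The leading coefficient in (2) is computed in $e$ steps. The $i$th step replaces the current vector $w$ by the leading coefficient of $\phi_i(u_i)w$, which is fixed by $\phi_i$.

Let $U$ be a maximal unipotent subgroup. Choose a chain $1=U_0\subset U_1\subset\dots\subset U$ of normal subgroups of $U$, each generated by its predecessor and one additive subgroup. Append these additive subgroups in order. The fixed space of each $U_i$ is stable under $U$. So, after these steps, the current vector is fixed by $U$.

In particular, it is fixed by the unipotent radical. For a Levi subgroup, which is semisimple, it is a sum $\sum v_\mu$ of nonzero highest weight vectors of distinct weights. For each simple root $\alpha$, append the root subgroup of $-\alpha$ and then that of $\alpha$. By the representation theory of $\mathrm{SL}_2$, these two steps replace the sum by a nonzero multiple of the subsum over the $\mu$ with $\langle\mu,\alpha^\vee\rangle$ maximal. After all the simple roots have been used, a single weight remains. Thus (2) holds. ∎

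**Lemma (5.3)** *In the notation of the proof of (5.1), let $\xi\subset H$ have length 2. Then the map $W\to H^0(\mathcal E_2|_\xi)$ is surjective.*

**Proof.** The algebra $\mathcal B:=H^0(\mathcal B_2|_\xi)$ has dimension 4. So $W$ and $\mathcal O(X)$ have the same image $A$ in it. This image generates $\mathcal B$ as an $\mathcal O_\xi$-module.

Suppose the map is not surjective. Then its image is spanned by one element $\bar x$ with $x\in A$, and $1,x$ form a basis of $\mathcal B$ over $\mathcal O_\xi$. So the coefficient of $x$ in any element of $A$ lies in $k$.

Write $x^2=\alpha x+\beta$. Then $x^3=(\alpha^2+\beta)x+\alpha\beta$. Hence $\alpha,\beta\in k$. Next, let $a=a_0+a_1x\in A$. Then $a_1\in k$. The coefficient of $x$ in $ax$ is $a_0+a_1\alpha$, so $a_0\in k$ too.

Therefore $\mathcal B=A\otimes_k\mathcal O_\xi$. In other words, the family over $\xi$ is constant, contrary to the hypothesis that $\xi$ is a subscheme of $H$. ∎

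**Corollary (5.4)** *Let $X$ be a smooth affine variety of dimension $n$ on which a connected semisimple group $G$ acts with a dense orbit. Then there is a closed embedding*
$$X\hookrightarrow\mathbf A^{\lfloor3n/2\rfloor+3}.$$
*For $k=\mathbf C$ and even $n>0$, the number 3 cannot be replaced by 0.*

**Proof.** We may assume $n\ge2$, as $X$ embeds in $\mathbf A^{2n+1}$. The invariant functions on $X$ are constant. So, by Luna's slice theorem [15], $X$ is a homogeneous vector bundle over a closed orbit $G/G_0$, with $G_0$ reductive. Choose a finite-dimensional $G$-module $\Gamma$ of sections generating this bundle. Then $\Gamma\rtimes G$ acts transitively on $X$, and has no nontrivial characters.

A Borel subgroup of $G$ has dimension $(\dim G+\operatorname{rk}G)/2$. A solvable subgroup of $G_0$ has dimension at most $(\dim G_0+\operatorname{rk}G_0)/2$. So every Borel orbit in $G/G_0$ has dimension at least $\frac12\dim(G/G_0)$. Hence every Borel orbit of $\Gamma\rtimes G$ in $X$ has dimension at least $n/2$.

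Set $m:=\lfloor3n/2\rfloor+2$. Then
$$2m\ge3n+3,\qquad 2n-m<n/2,\qquad 2n-m+3\le n .$$
So (5.1) yields the embedding.

Finally, let $X$ be the product of $n/2$ copies of the complement of a smooth conic in $\mathbf P^2_{\mathbf C}$. It is homogeneous under a product of copies of $\mathrm{SO}_3$. Forster [8] proved that it has no proper holomorphic embedding in $\mathbf C^{3n/2}$. ∎

## 6. References

[1] P. Achinger, *Wild ramification and $K(\pi,1)$ spaces*, Invent. Math. **210** (2017), 453–499.

[2] A. Asok, T. Bachmann, and M. J. Hopkins, *On $\mathbf P^1$-stabilization in unstable motivic homotopy theory*, arXiv:2306.04631.

[3] S. Bloch, M. P. Murthy, and L. Szpiro, *Zero cycles and the number of generators of ideals*, Mém. Soc. Math. France **38** (1989), 51–74.

[4] F. R. Cohen, *The homology of $\mathcal C_{n+1}$-spaces, $n\geq0$*, in "The homology of iterated loop spaces," Lecture Notes in Math. **533**, Springer-Verlag, 1976.

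[5] Y. Eliashberg and M. Gromov, *Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$*, Ann. of Math. **136** (1992), 123–135.

[6] P. Feller and I. van Santen, *Existence of embeddings of smooth varieties into linear algebraic groups*, arXiv:2007.16164.

[7] U. First and Z. Reichstein, *On the number of generators of an algebra*, arXiv:1610.08156.

[8] O. Forster, *Plongements des variétés de Stein*, Comment. Math. Helv. **45** (1970), 170–184.

[9] M. Gromov and Y. Eliashberg, *Removal of singularities of smooth mappings*, Math. USSR Izv. **5** (1971), 615–639.

[10] A. Haefliger, *Plongements différentiables dans le domaine stable*, Comment. Math. Helv. **37** (1962), 155–176.

[11] S. Kaliman, *Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$*, Proc. Amer. Math. Soc. **113** (1991), 325–334.

[12] S. Kleiman, *Multiple-point formulas I: Iteration*, Acta Math. **147** (1981), 13–49.

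[13] S. Kleiman, *Multiple-point formulas II: The Hilbert scheme*, in "Enumerative Geometry (Sitges, 1987)," Lecture Notes in Math. **1436**, Springer-Verlag, 1990, pp. 101–138.

[14] S. Kleiman, J. Lipman, and B. Ulrich, *The multiple-point schemes of a finite curvilinear map of codimension one*, Ark. Mat. **34** (1996), 285–326.

[15] D. Luna, *Slices étales*, Mém. Soc. Math. France **33** (1973), 81–105.

[16] I. Mabillard and U. Wagner, *Eliminating higher-multiplicity intersections, II. The deleted product criterion in the $r$-metastable range*, arXiv:1601.00876.

[17] S. Melikhov, *Lifting generic maps to embeddings. The double point obstruction*, arXiv:1711.03518.

[18] M. P. Murthy, *Zero cycles and projective modules*, Ann. of Math. **140** (1994), 405–434.

[19] J. Schürmann, *Embeddings of Stein spaces into affine spaces of minimal dimension*, Math. Ann. **307** (1997), 381–399.

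[20] A. K. Shukla and B. Williams, *Classifying spaces for étale algebras with generators*, arXiv:1902.07745.

[21] V. Srinivas, *On the embedding dimension of an affine variety*, Math. Ann. **289** (1991), 125–132.

[22] A. Szűcs, *The Gromov–Eliashberg proof of Haefliger's theorem*, Studia Sci. Math. Hungar. **17** (1982), 303–318.
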